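\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Par}{\mathbb{P}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

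\begin{document}

\title[Weighted restriction in high dimensions]{A weighted restriction estimate of optimal order in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weighted $L^2$ restriction estimate for the sphere and the paraboloid in $\R^d$ with exponent $C(2\al-d+1)/d$, where $\al\ge d/2$ is the dimension of the weight and $C$ is an absolute constant. In high dimensions this improves the Du--Zhang estimate for $d/2\le\al\le(1/2+c)d$. The proof uses additive combinatorics and Fisher information matrices. It determines, up to an absolute factor, the gap between $\al$ and the average Fourier decay rate of $\al$-dimensional measures: on the paraboloid for all $\al\ge d/2$, and on the sphere for all $\al\ge(d+1)/2$.
\end{abstract}
\maketitle

\section{Introduction}

How strongly can a Fourier extension concentrate on a fractal set, and how fast must the means of the Fourier transform of a fractal measure decay? These questions were recently studied in the plane by Wu \cite{Wu} and by Cao, Guo, Li and Wang \cite{CGLW}, where the known obstruction comes from Gauss sums. We show that, uniformly in the dimension, the same obstruction gives the correct loss up to an absolute factor in the exponent.

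\subsection{Overview}

Let $d\ge2$. Let $S$ be the unit sphere $\Sph^{d-1}$ or the truncated paraboloid
\[
\Par^{d-1}=\{(\xi,-|\xi|^2/2):\xi\in\R^{d-1},\ |\xi|\le1\},
\]
with surface measure $\sigma$, and put
\[
E_Sf(x):=\int_S e^{2\pi i x\cdot\xi}f(\xi)\,d\sigma(\xi).
\]
By a unit cube we mean a set $k+[0,1)^d$ with $k\in\Z^d$. A union $X$ of unit cubes is a {\bf Katz--Tao $\al$-set}, with constant $C_0\ge1$, if
\[
|X\cap B_r(x)|\le C_0r^\al\qquad\text{for all }x\in\R^d,\ r\ge1 .
\]
Our main theorem is the following.

\begin{theorem}\label{main}
There is an absolute constant $C_*$ with the following property. Let $d/2\le\al\le d$ and
\begin{equation}\label{gamma}
\ga=\ga(\al,d):=\min\Big\{1,\ C_*\frac{2\al-d+1}{d}\Big\}.
\end{equation}
Then, for every $R\ge1$ and every Katz--Tao $\al$-set $X\subset B_R(0)$,
\[
\|E_Sf\|_{L^2(X)}^2\lesssim R^{\ga}\|f\|_{L^2(S)}^2 .
\]
\end{theorem}

For a positive measure $\mu$ on $B_1(0)$ with total mass $\|\mu\|$, let $c_\al(\mu):=\sup_{x,r}r^{-\al}\mu(B_r(x))$. Let $\beta_p(\al,S)$ be the supremum of the numbers $\beta$ such that
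\[
\Big(\int_S|\wh\mu(R\xi)|^p\,d\sigma(\xi)\Big)^{2/p}\lesssim c_\al(\mu)\|\mu\|R^{-\beta}
\]
for all such $\mu$ and all $R\ge1$.

\begin{theorem}\label{decay}
Let $d/2\le\al\le d$. For every $1\le p\le2$,
\begin{equation}\label{decay-par}
\frac{2\al-d+1}{d+1}\le\al-\beta_p(\al,\Par^{d-1})\le C_*\frac{2\al-d+1}{d}.
\end{equation}
For the sphere,
\begin{equation}\label{decay-sph}
\frac{2\al-d}{d}\le\al-\beta_2(\al,\Sph^{d-1})\le C_*\frac{2\al-d+1}{d}.
\end{equation}
\end{theorem}

The point of the theorem is the pair of right-hand inequalities. The left-hand inequality in \eqref{decay-sph} is due to Luc\`a and Rogers \cite{LR19}; for $d\le4$ it already follows from the Knapp example. The left-hand inequality in \eqref{decay-par} is due to Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV} when $p=2$. We adapt their example to $p=1$ in Section \ref{section-example}. For $d=2$ its exponent $(2\al-1)/3$ is that of the Gauss sum example in \cite[Section 5]{CGLW}. Du \cite{Du} has improved both examples for $p=2$, and by Theorem \ref{decay} no such improvement can gain more than a constant factor when $\al\ge(d+1)/2$.

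The problem of finding $\beta_2(\al,\Sph^{d-1})$ goes back to Mattila's work on distance sets \cite{Mattila}. Wolff \cite{Wolff} solved it for $d=2$ and raised the case $p<2$, which motivates the planar estimates in \cite{Wu,CGLW,ZZ}. For $d\ge3$ even the case $p=2$ is open. After the work in \cite{Erdogan,LR19,DGOWWZ}, the best published bound known to us for $\al\ge d/2$ is
\[
\al-\beta_2(\al,S)\le\al/d,
\]
proved by Du and Zhang \cite{DZ}. Its right-hand side is never smaller than $1/2$, whereas at $\al=(d+1)/2$ the examples give about $1/d$. Theorem \ref{decay} shows that the examples have the right order. It improves the bound of \cite{DZ} whenever $2\al-d+1<d/(2C_*)$, which for large $d$ is a range of $\al$ of length comparable to $d$. In particular,
\[
\beta_2(\al,S)=\al-o(1)\qquad\text{if }d\to\infty\text{ and }\al/d\to1/2 .
\]
We have not computed $C_*$, and we claim nothing new in low dimensions.

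There is a similar consequence for Carleson's problem. Let $\al_d(s)$ be the supremum, over $f\in H^s(\R^d)$, of the Hausdorff dimension of the set where $e^{it\Delta}f$ does not converge to $f$ as $t\to0$. Pointwise values are understood as in \cite{BBCR}, where it is shown that $\al_d(s)=d-2s$ for $d/4\le s\le d/2$.

\begin{corollary}\label{divergence}
For $1/2\le s\le d/4$,
\[
\frac{d-4s}{d}\le\al_d(s)-(d-2s)\le5C_*\frac{d-4s+1}{d}.
\]
\end{corollary}

Here the lower bound is from \cite{LR17}, and the upper bound obtained in \cite{DZ} is $1-2s/d\ge1/2$.

The proof of Theorem \ref{main} uses neither decoupling nor multilinear restriction. We work with the Schr\"odinger flow and the time slices of the weight. Slices of about half the ambient dimension can exchange mass over long times only through subsets with small doubling. To such a subset we attach a matrix $0\le\Si(u)\le I$, which records the directions that it fills at scale $e^u$. Small doubling makes $\Si(u)$ close to a projection for most $u$. If two subsets exchange mass over time $e^g$, the uncertainty principle gives
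\[
\Si(u)+\Si'(g-u)\approx I .
\]
A wave packet argument reduces matters to the case $\Si'\approx\Si$. The relation can then hold for only a few $g$, since otherwise $\Si\approx I/2$, which is far from a projection. All errors are linear and have absolute constants, while $I/2$ is at trace distance about $d/2$ from every projection. This produces the factor $1/d$.

Several ingredients have known precedents. Additive energy was brought into the fractal uncertainty principle by Dyatlov and Zahl \cite{DyZ}, and the Balog--Szemer\'edi--Gowers theorem was applied to slices of tube families by Bourgain \cite{Bourgain}. Describing a measure by the subspaces it fills at each scale is the idea of Hochman's inverse theorem \cite{Hochman}, and Gaussian smoothing at all scales is used for a related purpose by Kittle \cite{Kittle}. Our reduction to long tubes is a variant of the two-ends argument in \cite{Wu,CGLW}. The information-theoretic tools are credited where they appear.

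\subsection{Structure of the article}

Section \ref{section-prelim} reduces Theorem \ref{main} to a recursive inequality for the Schr\"odinger flow and develops the properties of $\Si$. The recursion is proved in Section \ref{section-recursion}. Section \ref{section-decay} contains the applications, and Section \ref{section-example} gives the example and some remaining questions.

\subsection{Notation}

We put $e(z):=e^{2\pi iz}$, and write $|A|$ for Lebesgue measure and $\#A$ for cardinality. The constants in $\lesssim$ and $\sim$ may depend on the dimension, on $\al$ and on $C_0$. In contrast, \emph{the constants in $O(\cdot)$ are absolute}, unless a subscript is shown. Symmetric matrices are ordered as quadratic forms, $I$ is the identity, and $\|M\|$ is the \emph{trace norm} of a matrix $M$. Writing $M=(M+E)-E$, one sees that
\begin{equation}\label{trace}
E\ge0,\quad M\ge-E\qquad\Longrightarrow\qquad\|M\|\le\tr M+2\tr E .
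\end{equation}

\section{Preliminaries}\label{section-prelim}

For $f\in L^2(\R^n)$ let
\[
U(t)f(x):=\int_{\R^n}e(x\cdot\xi-t|\xi|^2/2)\wh f(\xi)\,d\xi .
\]
We prove a more general statement, in which the slices of the weight need not be related to each other.

\begin{theorem}\label{main-rewritten}
There is an absolute constant $C$ such that the following holds. Let $n\ge1$, $\al\ge n/2$ and
\[
\nu:=\frac{2\al-n+1}{n}.
\]
Let $X_t\subset\R^n$, $0\le t\le R$, be Katz--Tao $\al$-sets with a common constant $C_0$, depending measurably on $t$. If $\supp\wh f\subset[-2,2]^n$, then
\[
\int_0^R\|U(t)f\|_{L^2(X_t)}^2\,dt\lesssim R^{\min\{1,C\nu\}}\|f\|_2^2 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{main-rewritten}]
Take $C_*=4C$. For the paraboloid, let $n=d-1$ and let $X_t$ be the horizontal slices of $X$. Then $\nu\le4(2\al-d+1)/d$, and the claim follows after a translation in time.

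For the sphere, let $n=d$ and $X_t=X$. Given $h\in L^2(X)$, apply the dual of Theorem \ref{main-rewritten} to $e(-t/2)h(x)$. This gives
\[
\int_{[-2,2]^d}\Big|\int_0^Re\big(t(|\xi|^2-1)/2\big)\,dt\Big|^2|\wh h(\xi)|^2\,d\xi\lesssim R^{1+\ga}\|h\|_2^2 .
\]
Thus $R\int_\Omega|\wh h|^2\lesssim R^\ga\|h\|_2^2$, where $\Omega=\{\xi:||\xi|-1|\le(10R)^{-1}\}$. The same holds for the functions $x_jh/R$. By the fundamental theorem of calculus in the radial variable,
\[
\int_{\Sph^{d-1}}|\wh h|^2\,d\sigma\lesssim R\int_\Omega\big(|\wh h|^2+R^{-2}|\nabla\wh h|^2\big)\lesssim R^\ga\|h\|_2^2 ,
\]
which is dual to the required estimate.
\end{proof}

Until the end of Section \ref{section-recursion}, the parameters $n,\al,C_0$ and $\nu$ are fixed. Note that $\nu\ge1/n$.

\subsection{Localization and wave packet decomposition}\label{subsection-packets}

A {\bf family of length $R$} is a sequence $\bX=(X_t)_{t\in\Z}$ of Katz--Tao $\al$-sets with constant $C_0$, which are empty for $t$ outside some interval of length $R$. Let $\La_b(\bX)$ be the least constant such that
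\[
\sum_{t\in\Z}\|U(t)f\|_{L^2(X_t)}^2\le\La_b(\bX)\|f\|_2^2\qquad\text{whenever }\supp\wh f\subset[-b,b]^n .
\]
It is subadditive under unions of families. Let $\La(R)$ be the supremum of $\La_2(\bX)$ over families of length $R$, so that $1\lesssim\La(R)\le R+1$. A Galilean transformation with velocity $v\in\Z^n$ replaces $X_t$ by $X_t-tv$. Splitting $\wh f$ into unit cubes therefore shows that
\begin{equation}\label{galilean}
\La_b(\bX)\lesssim_b\La(R)\qquad\text{for every family $\bX$ of length }R .
\end{equation}

For an integer $R$, call $\bX$ {\bf local} if $X_t\subset[0,R)^n$ for all $t$ and $X_t=\emptyset$ for $t\notin[0,R]$. Then
\begin{equation}\label{localize}
\La(R)\lesssim1+\sup_{\bX\text{ local}}\La_3(\bX).
\end{equation}
Indeed, let $\chi$ be a smooth cutoff to $[-3,3]^n$ which equals $1$ on $[-2,2]^n$. For $0\le t\le R$ the kernel of $U(t)\chi(D)$ decays rapidly in $|x|$ outside $[-4R,4R]^n$. So on a cube $Q$ of side $R$ we may replace $f$ by $\chi(D)(\Id_{10Q}f)$ with a negligible error, and then sum over $Q$.

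The exchange of mass between two sets is measured by
\[
\omega_t(A,A'):=\|\Id_{A'}U(t)\Id_A\|_{L^2\to L^2}.
\]
The kernel of $U(t)$ is $(it)^{-n/2}e(|x-y|^2/2t)$. Hence, with $\mathcal F$ the Fourier transform,
\begin{equation}\label{omega}
\omega_t(A,A')=\|\Id_{A'/t}\,\mathcal F\,\Id_A\|_{L^2\to L^2}\qquad(t\ne0).
\end{equation}
In particular, $\omega_t$ does not change if either set is translated.

\begin{lemma}\label{near}
Let $\bX$ have length $R$, and let $r\ge1$. If $\omega_{t'-t}(X_t,X_{t'})\le1/R$ whenever $|t-t'|>r$, then $\La_4(\bX)\lesssim\La(r)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a real smooth cutoff to $[-5,5]^n$ which equals $1$ on $[-4,4]^n$, and let $Tf=(\Id_{X_t}U(t)\chi(D)f)_t$. The operator $\chi(D)^2$ is convolution with an integrable function. So the $(t',t)$ entry of $TT^*$ has norm $\lesssim\omega_{t'-t}(X_t,X_{t'})$ for $t\ne t'$. Group the times into consecutive half-open intervals of length $r$. By \eqref{galilean}, the blocks of $TT^*$ belonging to equal or adjacent intervals contribute $\lesssim\La(r)$. The other entries contribute $\lesssim1$ by Schur's test.
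\end{proof}

We also use the usual wave packet decomposition. If $\supp\wh f\subset[-3,3]^n$ and $R$ is large, then $f=\sum_Tc_T\varphi_T$. Here $T=(y,v)$, the point $y$ runs over a lattice of spacing $\sim R^{1/2}$, and $v\in[-4,4]^n$ runs over a lattice of spacing $\sim R^{-1/2}$. We call $T$ a tube. We have $\supp\wh\varphi_T\subset[-4,4]^n$ and $\sum_T|c_T|^2\lesssim\|f\|_2^2$. Every subsum satisfies $\|\sum c_T\varphi_T\|_2^2\lesssim\sum|c_T|^2$, and for $0\le t\le R$ and all $k$,
\begin{equation}\label{packet}
|U(t)\varphi_T(x)|\lesssim_kR^{-n/4}\big(1+R^{-1/2}|x-y-tv|\big)^{-k}.
\end{equation}
We say that $T$ {\bf meets} a set $A$ at time $t$ if $\dist(y+tv,A)\le R^{1/2+\nu}$. By \eqref{packet}, the tubes that do not meet $A$ contribute $\lesssim_kR^{-k}\|f\|_2$ on $A$. Such terms will be omitted.

\subsection{The dimension matrix}

Random vectors take values in $\R^n$ and have finite second moments. The letters $G,G'$ denote standard Gaussian vectors, independent of each other and of everything else.

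\begin{definition}
For a random vector $V$ and $u\in\R$, let $\phi=\E[G\mid V+e^uG]$ and
\[
J_V(u):=\E[\phi\phi^T],\qquad\Si_V(u):=I-J_V(u).
\]
We call $\Si_V(u)$ the {\bf dimension matrix} of $V$ at scale $e^u$.
\end{definition}

For example, if $V$ is uniform on a flat disc of radius much larger than $e^u$, then $\Si_V(u)$ is close to the orthogonal projection onto the plane of the disc. If $p$ is the density of $V+e^uG$, then $\phi=-e^u(\nabla p/p)(V+e^uG)$. So $J_V(u)$ is a normalized Fisher information matrix.

Suppose that $V'$ is independent of $V$. Then $\E[G\mid V+V'+e^uG]$ is a conditional expectation of $\phi$. Jensen's inequality and scaling give
\begin{equation}\label{monotone}
0\le\Si_V\le\Si_{V+V'}\le I,\qquad\Si_{aV}(u)=\Si_V(u-\log|a|)\quad(a\in\R\setminus\{0\}).
\end{equation}
Let $H_V(u)$ be the mutual information between $V$ and $V+e^uG$. De Bruijn's identity \cite{Stam,GSV} states that
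\begin{equation}\label{debruijn}
H_V(u)=\int_u^\infty\tr\Si_V(w)\,dw .
\end{equation}
Let $[V]_r$ be the cube of the grid $r\Z^n$ that contains $V$, and let $H$ denote Shannon entropy. Then
\begin{equation}\label{shannon}
H_V(\log r)=H([V]_r)+O_n(1).
\end{equation}
This is because both $H([V]_r\mid V+rG)$ and the mutual information of $V$ and $V+rG$ given $[V]_r$ are $O_n(1)$.

The first lemma is an inverse theorem with no dependence on $n$. The Hermite expansion in its proof is the one used for the entropic central limit theorem; see \cite{Barron}.

\begin{lemma}\label{projection}
If $V'$ is an independent copy of $V$, then
\[
\int_0^\infty\tr\big(\Si_V-\Si_V^2\big)(u)\,du\le4\big(H_{V+V'}(0)-H_V(0)\big).
\]
\end{lemma}

\begin{proof}
Fix $u$, and put $r=e^u$, $W=V+V'$, $J=J_V(u)$ and
\[
a(u)=\tr\big(\Si_W(u)-\Si_V(u)\big),\qquad b(u)=\tr\big(\Si_W(u+\log\sqrt2)-\Si_V(u)\big).
\]
Let $\phi=\E[G\mid V+rG]$ and $\psi(G)=\E[\phi\mid G]$.

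The vector $\E[G\mid W+rG]$ is a conditional expectation of $\phi$, so its $L^2$ distance from $\phi$ is $a(u)^{1/2}$. The same is true of $\phi^*=\E[G\mid V'+rG]$ in place of $\phi$. Given $G$, the vectors $\phi$ and $\phi^*$ are independent with the same law. Hence
\[
\E|\phi-\psi(G)|^2=\tfrac12\E|\phi-\phi^*|^2\le2a(u).
\]

Next let $\phi'=\E[G'\mid V'+rG']$, $\wt G=(G+G')/\sqrt2$ and $Z=W+\sqrt2\,r\wt G$. Then $\E[\wt G\mid Z]$ is the conditional expectation of $(\phi+\phi')/\sqrt2$ given $Z$. Since $\phi$ and $\phi'$ are independent with mean zero, the $L^2$ distance between these two vectors is $b(u)^{1/2}$. Averaging over $V$ and $V'$, we find that $(\psi(G)+\psi(G'))/\sqrt2$ lies within $b(u)^{1/2}$ of a function of $\wt G$.

Expand $\psi=\sum_{k\ge1}\psi_k$ according to the degree in Hermite polynomials. By Mehler's formula, $\E[\psi_k(G)\mid\wt G]=2^{-k/2}\psi_k(\wt G)$. Therefore
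\[
\sum_{k\ge1}(1-2^{1-k})\,\E|\psi_k(G)|^2\le b(u),
\]
and so $\E|\psi(G)-\psi_1(G)|^2\le2b(u)$. Finally $\psi_1(G)=\E[\phi G^T]G=JG$. It follows that
\[
\tr(J-J^2)=\E|\phi|^2-\E|\psi_1(G)|^2\le2a(u)+2b(u).
\]
Now use $J-J^2=(\Si_V-\Si_V^2)(u)$, and integrate with \eqref{debruijn}.
\end{proof}

The second lemma is a consequence of the matrix form of Stam's inequality \cite{Stam}.

\begin{lemma}\label{shift}
For $0<s\le1$,
\[
\int_0^\infty\|\Si_V(u+s)-\Si_V(u)\|\,du\le14\int_0^\infty\tr\big(\Si_V-\Si_V^2\big)(u)\,du .
\]
\end{lemma}

\begin{proof}
Keep $r$, $\phi$ and $J$ as above. Let $\lambda=e^{2s}-1<7$ and $Z=V+rG+r\sqrt\lambda\,G'$. Put $\wt\phi=(1+\lambda)^{-1/2}\,\E[G+\sqrt\lambda\,G'\mid Z]$, so that $J_V(u+s)=\E[\wt\phi\wt\phi^T]$. We have
\[
\E[\phi\mid Z]=\E[G\mid Z]=\lambda^{-1/2}\,\E[G'\mid Z]=(1+\lambda)^{-1/2}\wt\phi .
\]
Thus $(1+\lambda)^{-1/2}\wt\phi$ is a conditional expectation of $B\phi+\lambda^{-1/2}(I-B)G'$, for any matrix $B$. With $B=(I+\lambda J)^{-1}$, Jensen's inequality gives
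\[
J_V(u+s)\le(1+\lambda)J(I+\lambda J)^{-1}\le J+\lambda(J-J^2).
\]
So $\Si_V(u+s)-\Si_V(u)\ge-7(\Si_V-\Si_V^2)(u)$. The trace of the left side has nonpositive integral over $[0,\infty)$, and \eqref{trace} finishes the proof.
\end{proof}

The third lemma is an uncertainty principle. It rests on Carlen's identity for the coherent state transform \cite{Carlen}.

\begin{lemma}\label{uncertainty}
Let $V$ and $W$ have densities $|f|^2$ and $|\wh f|^2$. Then, for every $u$,
\[
\Si_V(u)+\Si_W(-u-\log4\pi)\ge I .
\]
\end{lemma}

\begin{proof}
Put $r=e^u$ and $r'=(4\pi r)^{-1}$. Let $\varphi$ be the square root of the density of $rG$. Then $|\wh\varphi|^2$ is the density of $r'G$. Fix a unit vector $\theta$, and let
\[
F(x,\xi)=\int f(y)\varphi(y-x)e(-\xi\cdot y)\,dy .
\]
Define $F_1$ in the same way with $r^{-1}(\theta\cdot z)\varphi(z)$ in place of $\varphi(z)$. By Plancherel's theorem, $\iint|F_1|^2=1$, and the marginals of $P=|F|^2$ are the densities of $V+rG$ and $W+r'G$. Differentiation gives
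\[
r\,\theta\cdot\nabla_xP=\operatorname{Re}(\overline FF_1),\qquad r'\theta\cdot\nabla_\xi P=\operatorname{Im}(\overline FF_1).
\]
By the Cauchy--Schwarz inequality, passing to a marginal does not increase Fisher information. Hence
\[
\theta^T\big(J_V(\log r)+J_W(\log r')\big)\theta\le\iint_{P>0}\frac{|\overline FF_1|^2}{P}\le1 .\qedhere
\]
\end{proof}

\subsection{Induction on scales}

The next proposition is the core of the paper.

\begin{proposition}\label{recursion}
Suppose $\nu\le1/10$. For every sufficiently large perfect square $R$,
\[
\La(R)\lesssim(\log R)\,\La(R^{1-\nu})+R^{O(\nu)}\La(R^{1/2}).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main-rewritten} from Proposition \ref{recursion}]
The exponent $1$ follows from conservation of mass. Taking $C\ge10$, we may assume $\nu\le1/10$. Let $\eta=\limsup_{R\to\infty}\log\La(R)/\log R\in[0,1]$. Since $\La$ is nondecreasing, the proposition gives
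\[
\eta\le\max\{(1-\nu)\eta,\ O(\nu)+\eta/2\}.
\]
Hence $\eta=O(\nu)$, and $\La(R)\lesssim R^{\eta+\nu}=R^{O(\nu)}$. Apply this to $U(s)f$ and the family $(X_{s+t})_{t\in\Z}$, and integrate over $s\in[0,1)$.
\end{proof}

\section{Proof of the recursive estimate}\label{section-recursion}

Assume $\nu\le1/10$. By \eqref{localize}, it is enough to bound $\La_3(\bX)$ for a local family $\bX$. Put
\[
L=\log R,\qquad\rho=R^{1-\nu},\qquad K=R^{n\nu}\ge R,\qquad\de=\log K=n\nu L\ge L .
\]
We take $R$ so large that constants depending on $n,\al,C_0$ can be absorbed, multiplicative ones into $K$ and additive ones into $\de$. In particular,
\begin{equation}\label{KT}
|X_t\cap Q|\le Kr^{n/2}\qquad\text{for every cube $Q$ of side }r\in[1,R].
\end{equation}
Two dimension matrices differ by at most $n$ in trace norm. So moving an endpoint of integration by $O(\nu L)$ changes the integrals below by $O(\de)$. We use this without further comment.

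\subsection{Decomposition into pieces}

Call a union $Y$ of unit cubes {\bf inert} if
\[
\mathcal E(Y):=\|\Id_Y*\Id_Y\|_2^2\le K^{-21}R^{3n/2}.
\]
Since $\mathcal E(Y)\le|Y|^3$, this holds whenever $|Y|\le K^{-7}R^{n/2}$.

\begin{lemma}\label{inert}
If $Y_t\subset X_t$ is inert for every $t$, then $\La_4(\bY)\lesssim\La(\rho)$.
\end{lemma}

\begin{proof}
Let $f$ be supported in $Y_t$ with $\|f\|_2=1$, and let $h=\mathcal E(Y_t)^{-1/6}$. Write $f=f_1+f_2$ with $f_1=f\Id_{|f|\le h}$. Then $\|\wh f_1\|_4^4\le h^4\mathcal E(Y_t)$ and $\|\wh f_2\|_4^4\le\|f_2\|_1^2\le h^{-2}$. Hence $\|\wh f\|_4\le2\mathcal E(Y_t)^{1/12}$. For $|t-t'|>\rho$, H\"older's inequality, \eqref{omega} and \eqref{KT} give
\[
\omega_{t'-t}(Y_t,Y_{t'})\le2\big(\rho^{-n}|Y_{t'}|\big)^{1/4}\mathcal E(Y_t)^{1/12}\le2K^{-5/4}\le1/R .
\]
Now apply Lemma \ref{near}.
\end{proof}

We use the Balog--Szemer\'edi--Gowers theorem together with the Pl\"unnecke--Ruzsa inequality, in the following form \cite[Chapters 2 and 6]{TV}. Let $P$ be a finite subset of an abelian group with at least $(\#P)^3/M$ solutions of $p_1+p_2=p_3+p_4$, where $M\ge2$. Then some $P'\subset P$ satisfies $\#P'\ge M^{-O(1)}\#P$ and $\#(P'+P'+P'-P')\le M^{O(1)}\#P'$.

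Suppose $Y=P+[0,1)^n\subset X_t$ is not inert, where $P\subset\Z^n$. Then $\#P\ge K^{-7}R^{n/2}$, and the number of solutions in $P$ is at least $\mathcal E(Y)\ge K^{-24}(\#P)^3$. We remove $P'+[0,1)^n$ from $Y$ and repeat. In this way each $X_t$ becomes the disjoint union of an inert set and of sets $A$, called {\bf pieces}, such that
\begin{equation}\label{piece}
|A|\ge K^{-O(1)}R^{n/2},\qquad|A+A+A-A|\le K^{O(1)}|A| .
\end{equation}
Each piece carries its time $t$ as a label. By \eqref{KT}, the number of pieces at all times together is at most $K^{C_1}$, where $C_1$ is absolute.

\subsection{Dimension matrices of pieces}

For a piece $A$, let $V_A$ be uniformly distributed on $A$, and put
\[
\Si_A:=\Si_{V_A},\qquad M_j^A:=\int_j^{j+1}\Si_A(u)\,du\quad(j\in\Z).
\]
By \eqref{shannon} and \eqref{piece}, the right side in Lemma \ref{projection} is $O(\de)$ for $V=V_A$. With Lemma \ref{shift} we obtain
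\begin{align}
&\int_0^\infty\tr(\Si_A-\Si_A^2)(u)\,du=O(\de),\label{A1}\\
&\int_0^\infty\|\Si_A(u+s)-\Si_A(u)\|\,du=O(\de)\qquad(0\le s\le1).\label{A2}
\end{align}
In particular, $\Si_A$ is within $O(\de)$ of the step function $M^A_{\lfloor u\rfloor}$ in $L^1[0,\infty)$. Also, by \eqref{debruijn}, \eqref{shannon} and \eqref{KT}, for $0\le g\le L$,
\begin{equation}\label{A3}
\int_0^g\tr\Si_A(u)\,du\le H\big([V_A]_1\mid[V_A]_{e^g}\big)+O_n(1)\le\frac{ng}2+O(\de).
\end{equation}

Call two pieces $A,A'$ at times $t\ne t'$ {\bf linked} if $\omega_{t'-t}(A,A')\ge K^{-2C_1-1}$. By the triangle inequality and Lemma \ref{near}, if $\bY$ is the union of a collection of pieces, then
\begin{equation}\label{unlinked}
\La_3(\bY)\lesssim\La(r),\quad\text{provided that no two of them with $|t-t'|>r$ are linked.}
\end{equation}

\begin{lemma}\label{duality}
Let $A,A'$ be linked pieces at times $t,t'$ with $|t-t'|>R^{1/2}$, and let $g=\lfloor\log|t-t'|\rfloor$. Then
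\[
\int_0^g\|\Si_A(u)+\Si_{A'}(g-u)-I\|\,du=O(\de).
\]
\end{lemma}

\begin{proof}
Let $\tau=t'-t$. By \eqref{omega}, there is $h$ with $\|h\|_2=1$ such that $\wh h$ vanishes outside $A'/\tau$ and $\|h\|_{L^2(A)}\ge K^{-O(1)}$. Let
\[
\chi=|A|^{-1}\Id_{A-A}*\Id_A .
\]
This Lipschitz function equals $1$ on $A$ and vanishes outside $A+A-A$. Moreover $\|\wh\chi\|_1\le(|A-A|/|A|)^{1/2}\le K^{O(1)}$. Put $f=\chi h/\|\chi h\|_2$, a compactly supported function in $H^1$. Let $V$ and $W$ have densities $|f|^2$ and $|\wh f|^2$, and be independent of $V_A$ and $V_{A'}$.

We have $\wh f=\int\wh h(\cdot-\zeta)\,d\lambda(\zeta)$ for a complex measure $\lambda$ with total variation $\|\lambda\|\le K^{O(1)}$. Approximate this integral by $k$ independent samples from $|\lambda|/\|\lambda\|$, as in Maurey's empirical method. The mean square error in $L^2$ is at most $\|\lambda\|^2/k$. Hence there is a set $F$ with $\#F\le K^{O(1)}$ such that $\tau W\in A'+F$ with probability at least $1-1/K$.

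On this event, $Z=\tau W+V_{A'}$ lies in a fixed collection of $K^{O(1)}|A'|$ unit cubes. Conditioning on whether the event occurs, we get
\begin{align*}
\int_0^L\tr\Si_Z(u)\,du&\le H\big([Z]_1\mid[Z]_R\big)+O_n(1)\\
&\le\log\big(K^{O(1)}|A'|\big)+\frac{nL}K+O_n(1).
\end{align*}
On the other hand, $\int_0^L\tr\Si_{A'}=\log|A'|+O_n(1)$. Put $E'=\Si_Z-\Si_{A'}$. By \eqref{monotone},
\[
\Si_{\tau W}\le\Si_{A'}+E',\qquad E'\ge0,\qquad\int_0^L\tr E'(u)\,du=O(\de).
\]
Since $V+V_A\in A+A+A-A$, the same argument gives $\Si_V\le\Si_A+E$ with $E\ge0$ and $\int_0^L\tr E=O(\de)$.

Let $g'=\log(|\tau|/4\pi)$. Lemma \ref{uncertainty} and \eqref{monotone} now yield
\[
\Si_A(u)+\Si_{A'}(g'-u)-I\ge-E(u)-E'(g'-u).
\]
By \eqref{A3}, the trace of the left side has integral at most $O(\de)$ over $[0,g']$. So \eqref{trace} proves the claim with $g'$ in place of $g$. As $|g-g'|\le3$, the lemma follows from \eqref{A2}.
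\end{proof}

We want to apply Lemma \ref{duality} with $\Si_A\approx\Si_{A'}$. There are too many possible functions $\Si_A$ to arrange this by pigeonholing alone, so we split the pieces into two types.

\begin{definition}
Let $m\ge2$ be an integer and $C_2\ge1$. A piece $A$ is {\bf periodic} if there are $m$ distinct integers $p_i\in[-L/4,L/4]$ such that
\[
\int_{L/2}^L\|\Si_A(u+p_i)-\Si_A(u)\|\,du\le C_2\de\qquad\text{for every }i .
\]
\end{definition}

The absolute constant $C_2$ is chosen in Proposition \ref{nonperiodic}, independently of $m$. The integer $m=m(n)$ is chosen in Lemma \ref{classes}.

\subsection{Non-periodic scenario}

In this subsection, a {\bf box} is a cube of the grid $R^{1/2}\Z^n$, and $N(B)$ is the number of boxes that intersect a set $B$. For a piece $A$ and a box $Q$, choosing well separated points of $B$ shows that $N(B)\,|A\cap Q|\lesssim|B+A|$. Apply this with $B=A$, and then with $B=A-A$ and $|A\cap Q|$ maximal. By \eqref{piece},
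\begin{equation}\label{boxes}
|A\cap Q|\le K^{O(1)}\frac{|A|}{N(A)},\qquad N(A-A)\le K^{O(1)}N(A).
\end{equation}
The first bound and \eqref{shannon} give
\begin{equation}\label{box-entropy}
H_{V_A}(L/2)\ge\log N(A)-O(\de).
\end{equation}

\begin{lemma}\label{triple}
Let $A_0,A_1,A_2$ be pieces with $N\le N(A_i)<2N$, at times $t_0,t_1,t_2$ which are at least $\rho$ apart. Suppose that at least $K^{-O(1)}N^2$ tubes meet all three pieces at their respective times. Then
\[
\int_{L/2}^L\|\Si_{A_0}(u+s)-\Si_{A_1}(u)\|\,du=O(\de),\qquad\text{where }s=\log\frac{|t_2-t_0|}{|t_2-t_1|}.
\]
\end{lemma}

\begin{proof}
Let $(a_0,a_1,a_2)=R^{-1}(t_2-t_1,\ t_0-t_2,\ t_1-t_0)$, so that $R^{-\nu}\le|a_i|\le1$. Let $B_i$ be the open $2R^{1/2+\nu}$-neighborhood of $a_iA_i$. By \eqref{boxes},
\[
N(B_i)\le K^{O(1)}N,\qquad|B_i-B_i|\le K^{O(1)}NR^{n/2}.
\]
Each of the given tubes $(y,v)$ produces points $b_i=a_i(y+t_iv)$ within $R^{1/2+\nu}$ of $a_iA_i$, and $b_0+b_1+b_2=0$. The boxes containing $b_0$ and $b_2$ determine $v$ up to an error $\lesssim R^{-1/2+2\nu}$, and $y$ up to an error $\lesssim R^{1/2+2\nu}$. So they determine the tube up to $K^{O(1)}$ choices.

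By pigeonholing, there is a box, with center $z$, which contains $b_2$ for at least $K^{-O(1)}N$ of the tubes. The corresponding points $b_0$ occupy at least $K^{-O(1)}N$ boxes. All these boxes lie in $D=B_0\cap(-z-B_1)$, so $|D|\ge K^{-O(1)}NR^{n/2}$. Ruzsa's triangle inequality gives
\[
|B_0+B_1|\le\frac{|B_0-D|\,|D+B_1|}{|D|}\le\frac{|B_0-B_0|\,|B_1-B_1|}{|D|}\le K^{O(1)}NR^{n/2}.
\]
Hence $N(a_0A_0+a_1A_1)\le K^{O(1)}N$.

Let $Z=a_0V_{A_0}+a_1V_{A_1}$, with independent summands. Then $H_Z(L/2)\le\log N+O(\de)$. By \eqref{box-entropy}, \eqref{monotone} and \eqref{debruijn}, also $H_{a_iV_{A_i}}(L/2)\ge\log N-O(\de)$. Since $\Si_Z\ge\Si_{a_iV_{A_i}}$, it follows that
\[
\int_{L/2}^\infty\big\|\Si_Z(u)-\Si_{A_i}(u-\log|a_i|)\big\|\,du=O(\de)\qquad(i=0,1).
\]
The triangle inequality and a shift of $u$ by $\log|a_1|$ complete the proof.
\end{proof}

\begin{proposition}\label{nonperiodic}
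If $C_2$ is a sufficiently large absolute constant, then for every $m$ the union $\bY$ of the non-periodic pieces satisfies $\La_3(\bY)\lesssim_mL\,\La(\rho)$.
\end{proposition}

\begin{proof}
At the cost of a factor $\lesssim L$, we keep only the non-periodic pieces with $N\le N(A)<2N$, for one dyadic $N$. By \eqref{boxes}, every box $Q$ then satisfies
\begin{equation}\label{Ybox}
|Y_t\cap Q|\le K^{O(1)}R^{n/2}N^{-1},
\end{equation}
with an exponent that does not depend on $C_2$.

Divide the times into consecutive intervals of length $\rho$. Call a tube {\bf rich} if at least $4\cdot20^m$ of these intervals contain a time $t$ at which it meets $Y_t$. Split $f=f_{\rm poor}+f_{\rm rich}$ accordingly. On each interval, apply \eqref{galilean} to the sum of those packets of $f_{\rm poor}$ that meet $\bY$ during that interval. This gives
\[
\sum_t\|U(t)f_{\rm poor}\|_{L^2(Y_t)}^2\lesssim_m\La(\rho)\|f\|_2^2 .
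\]

\smallskip\noindent
\emph{There are few rich tubes.} We claim that for any absolute constant $b$, we can choose $C_2$ so that
\begin{equation}\label{few-rich}
\#\{\text{rich tubes}\}\le K^{-2b}N^2 .
\end{equation}
Call a triple of pieces unpopular if fewer than $K^{-2b-3C_1}N^2$ tubes meet all three. There are at most $K^{3C_1}$ triples. So it suffices to show that every rich tube meets an unpopular triple.

Suppose that a rich tube does not. It meets $\bY$ at a set $\cT_1$ of $2\cdot20^m$ times which are at least $\rho$ apart. By pigeonholing, choose $\cT_1\supset\cT_2\supset\dots\supset\cT_{m+1}$ with
\[
\#\cT_{i+1}\ge\tfrac1{20}\#\cT_i,\qquad\diam\cT_{i+1}\le\tfrac1{20}\diam\cT_i .
\]
Pick $t_0\in\cT_{m+1}$, and then $t_i\in\cT_i$ with $|t_i-t_0|\ge\frac12\diam\cT_i>0$. Thus $|t_{i+1}-t_0|\le|t_i-t_0|/10$. It follows that the $m$ numbers
\[
s_i=\log\frac{|t_i-t_0|}{|t_i-t_1|}\in[-\nu L,\nu L]\qquad(2\le i\le m+1)
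\]
differ from each other by at least $\log10-\log(11/9)>2$.

Let $A_i$ be a piece of $\bY$ that the tube meets at time $t_i$. Lemma \ref{triple} applies to $(A_0,A_1,A_i)$ for each $i\ge2$. So all the functions $\Si_{A_0}(\cdot+s_i)$ are within $O(\de)$ of $\Si_{A_1}$ in $L^1[L/2,L]$. By \eqref{A2}, the distinct integers $p_i=\lfloor s_i-s_2\rfloor$ satisfy
\[
\int_{L/2}^L\|\Si_{A_0}(u+p_i)-\Si_{A_0}(u)\|\,du=O(\de),
\]
with a constant that depends on $b$ but not on $m$ or $C_2$. For large $C_2$ this makes $A_0$ periodic, a contradiction. This proves \eqref{few-rich}.

\smallskip\noindent
\emph{The contribution of the rich tubes.} Call a box heavy at time $t$ if at least $K^{-b}N$ rich tubes meet it at that time. If $Q$ is not heavy, then \eqref{packet}, \eqref{Ybox} and the Cauchy--Schwarz inequality give
\[
\|U(t)f_{\rm rich}\|_{L^2(Y_t\cap Q)}^2\le K^{O(1)-b}\sum_{T\text{ meets }Q\text{ at time }t}|c_T|^2 .
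\]
A tube meets $\lesssim K$ boxes at each time. So for large $b$, these boxes contribute $\lesssim\|f\|_2^2$ in total.

By \eqref{few-rich}, there are $\lesssim K^{1-b}N$ heavy boxes at each time. By \eqref{Ybox}, the part of $Y_t$ inside them has measure at most $K^{O(1)-b}R^{n/2}$. For large $b$ it is inert, and by Lemma \ref{inert} it contributes $\lesssim\La(\rho)\|f\|_2^2$. We fix such an absolute $b$, and then $C_2$.
\end{proof}

\subsection{Periodic scenario}

A periodic piece has a dimension matrix that can be recovered from a few scales.

\begin{lemma}\label{classes}
If $m$ is large in terms of $n$, the periodic pieces can be divided into at most $R^\nu$ classes such that
\[
\int_{L/2}^L\|\Si_A(u)-\Si_{A'}(u)\|\,du=O(\de)
\]
whenever $A$ and $A'$ are in the same class.
\end{lemma}

\begin{proof}
Fix a periodic piece $A$, with integers $p_1,\dots,p_m$, and write $M_j=M_j^A$. Let $\mathcal J$ be the set of integers $j$ with $[j,j+1]\subset[L/2,L]$. Then $\sum_{j\in\mathcal J}\|M_{j+p_i}-M_j\|\le C_2\de$ for each $i$.

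Form a random set $D$ by selecting each integer in $[0,2L]$ independently with probability $m^{-1/2}$. For $j\in\mathcal J$, let $M_j^*$ be the mean of those $M_{j+p_i}$ for which $j+p_i\in D$, and let $M_j^*=0$ if there are none. The indices $i$ play symmetric roles, so
\[
\E\|M_j^*-M_j\|\le\frac1m\sum_{i=1}^m\|M_{j+p_i}-M_j\|+ne^{-\sqrt m}.
\]
Assume $ne^{-\sqrt m}\le1$, and recall that $L\le\de$. By Markov's inequality, some $D$ satisfies
\[
\#D\le9Lm^{-1/2},\qquad\sum_{j\in\mathcal J}\|M_j^*-M_j\|=O(\de).
\]
Round each $M_k$, $k\in D$, to a fixed finite $1$-net of $\{0\le M\le I\}$. This adds an error of at most $L$.

Thus $\Si_A$ is determined on $[L/2,L]$, up to $O(\de)$ in $L^1$, by the integers $p_i$, the set $D$ and the rounded matrices. The number of possible such data is at most
\[
L^m\exp\big(O_n(Lm^{-1/2}\log m)\big).
\]
This is at most $R^{1/n}\le R^\nu$ if $m=m(n)$ is large and then $R$ is large.
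\end{proof}

Next we show that a dimension matrix can be complementary to its own reflection only rarely.

\begin{lemma}\label{few-scales}
Let $A$ be a piece. Let $\cG$ be a set of integers in $[L/2-1,L]$ such that
\[
\int_0^g\|\Si_A(u)+\Si_A(g-u)-I\|\,du=O(\de)\qquad\text{for all }g\in\cG .
\]
Then $\#\cG=O(\nu L)$.
\end{lemma}

\begin{proof}
Assume $\cG\ne\emptyset$, and put $M_j=M_j^A$ and $\ell=\lfloor L/10\rfloor$. For $g\in\cG$,
\begin{equation}\label{reflection}
\sum_{j=0}^{g-1}\|M_j+M_{g-1-j}-I\|=O(\de).
\end{equation}
Choose $g_0\in\cG$ such that $P=(\cG-g_0)\cap[0,\ell]$ has $k\ge\#\cG/6$ elements. Combining \eqref{reflection} for $g_0$ and for $g_0+p$, we get
\begin{equation}\label{period}
\sum_{j=0}^{g_0-1}\|M_{j+p}-M_j\|=O(\de)\qquad(p\in P).
\end{equation}
By \eqref{A2}, this holds for $p=1$ as well.

Consider the graph on $\{0,1,\dots,g_0-\ell\}$ in which $x$ and $y$ are joined if $|x-y|\in P\cup\{1\}$. It is connected. Since $g_0-\ell\ge2\ell$, every closed neighborhood has at least $k$ vertices. Along a shortest path, every third vertex has a closed neighborhood disjoint from the others, so the diameter is $O(L/k)$. Summing \eqref{period} along a shortest path, we obtain
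\begin{equation}\label{windows}
\sum_{j=0}^{\ell-1}\|M_{y+j}-M_j\|=O(\Delta)\quad(0\le y\le g_0-\ell),\qquad\Delta:=\frac{\de L}k\ge\de .
\end{equation}

Sum \eqref{windows} over $0\le y<2\ell$. Every pair $(j,j')$ with $0\le j<\ell\le j'<2\ell$ occurs in the sum. Hence some $M=M_{j'}$ satisfies
\[
\sum_{j=0}^{\ell-1}\|M_j-M\|=O(\Delta).
\]
By \eqref{windows} with $y=g_0-\ell$, the same bound holds with $M_{g_0-1-j}$ in place of $M_j$. Now \eqref{reflection} gives $\ell\,\|2M-I\|=O(\Delta)$. Therefore
\[
\int_0^\ell\|\Si_A(u)-I/2\|\,du=O(\Delta).
\]
If $0\le\Si\le I$, then $n/4\le\tr(\Si-\Si^2)+\|\Si-I/2\|$. Integrating and using \eqref{A1}, we conclude that $n\ell=O(\Delta)$. This says that $k=O(\de/n)=O(\nu L)$.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Proposition \ref{recursion}]
The inert parts of the $X_t$ and the non-periodic pieces contribute $\lesssim L\,\La(\rho)$, by Lemma \ref{inert} and Proposition \ref{nonperiodic}. Consider next the periodic pieces that are not linked to any periodic piece at a time distance greater than $\rho$. By \eqref{unlinked}, they contribute $\lesssim\La(\rho)$.

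Each remaining piece $A$ is periodic and is linked to a periodic piece $A'$ with
\[
g=\lfloor\log|t-t'|\rfloor\in[(1-\nu)L-1,\ L].
\]
By Lemma \ref{duality}, the restriction of $\Si_A$ to $[0,L/2]$ is determined, up to $O(\de)$ in $L^1$, by $g$ and the class of $A'$ in Lemma \ref{classes}. The restriction to $[L/2,L]$ is determined in the same sense by the class of $A$. So the remaining pieces fall into at most $LR^{2\nu}$ groups, and within a group the functions $\Si_A$ are pairwise within $O(\de)$ in $L^1[0,L]$.

Fix a group. Let $\cG$ be the set of values of $\lfloor\log|t-t'|\rfloor$ over its linked pairs with $|t-t'|>R^{1/2}$. By Lemma \ref{duality}, any one piece of the group satisfies the hypothesis of Lemma \ref{few-scales} with this $\cG$. Hence $\#\cG=O(\nu L)$. Give the time $t$ the color
\[
\big(\lfloor e^{-g}t\rfloor\bmod4\big)_{g\in\cG}.
\]
There are $4^{\#\cG}=R^{O(\nu)}$ colors. If $e^g\le|t-t'|<e^{g+1}$, then $\lfloor e^{-g}t\rfloor$ and $\lfloor e^{-g}t'\rfloor$ differ by $1$, $2$ or $3$. So two pieces of the group with the same color and $|t-t'|>R^{1/2}$ are never linked. By \eqref{unlinked}, each color contributes $\lesssim\La(R^{1/2})$. Summing over the colors and the groups finishes the proof.
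\end{proof}

\section{Decay of Fourier transforms of fractal measures}\label{section-decay}

We first pass from sets to measures. Let $\mu$ be a measure on $B_1(0)$ with $0<c_\al(\mu)<\infty$. For each unit cube $Q$, put
\[
w_Q=c\,c_\al(\mu)^{-1}R^\al\mu(R^{-1}Q),
\]
where $c=c(d)>0$ is so small that $w_Q\le1$. List the cubes with $w_Q>0$ so that those inside any dyadic cube are consecutive. Assign to them consecutive half-open intervals of $\R$, of lengths $w_Q$. For $z\in[0,1)$, let $X^z$ be the union of the cubes whose interval intersects $z+\Z$.

A dyadic cube of side $r\ge1$ contains $\lesssim r^\al$ cubes of $X^z$, so $X^z$ is a Katz--Tao $\al$-set. A cube $Q$ lies in $X^z$ for a set of $z$ of measure $w_Q$. Averaging Theorem \ref{main} over $z$ gives
\[
\sum_Qw_Q\|E_Sf\|_{L^2(Q)}^2\lesssim R^\ga\|f\|_2^2 .
\]
The same bound holds for each derivative of $E_Sf$. By the Sobolev embedding on each $Q$,
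\begin{equation}\label{measure}
\int|E_Sf(Rx)|^2\,d\mu(x)\lesssim c_\al(\mu)R^{\ga-\al}\|f\|_{L^2(S)}^2 .
\end{equation}

\begin{proof}[Proof of the upper bounds in Theorem \ref{decay}]
By duality, the Cauchy--Schwarz inequality and \eqref{measure},
\[
\int_S|\wh\mu(R\xi)|^2\,d\sigma(\xi)=\sup_{\|f\|_2=1}\Big|\int E_Sf(Rx)\,d\mu(x)\Big|^2\lesssim c_\al(\mu)\|\mu\|R^{\ga-\al}.
\]
Thus $\beta_2(\al,S)\ge\al-\ga$. H\"older's inequality gives $\beta_p\ge\beta_2$ for $1\le p\le2$.
\end{proof}

\begin{proof}[Proof of the upper bound in Corollary \ref{divergence}]
Let $\wh f$ be supported where $|\xi|\sim\lambda\ge1$. In polar coordinates,
\[
\sup_t|e^{it\Delta}f(x)|\le\int_{r\sim\lambda}\big|E_{\Sph^{d-1}}[\wh f(r\,\cdot)](rx)\big|\,r^{d-1}\,dr ,
\]
and the right side also dominates all radial frequency truncations of $e^{it\Delta}f$. By \eqref{measure} and the Cauchy--Schwarz inequality, its $L^2(\mu)$ norm is
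\[
\lesssim c_\al(\mu)^{1/2}\lambda^{(d-\al+\ga)/2}\|f\|_2 .
\]
Summing over dyadic $\lambda$, we obtain the maximal estimate from $H^s$ to $L^2(\mu)$ whenever $\al>d-2s+\ga(\al,d)$. By density and Frostman's lemma, as in \cite{BBCR}, this implies $\al_d(s)\le\al$.

Take $\al=d-2s+a$, where $\min\{1,5C_*(d-4s+1)/d\}<a\le2$. Then $\al\ge d/2$, and we may assume $\al\le d$. Since $2\al-d+1\le5(d-4s+1)$, we have $\ga(\al,d)<a$, as required.
\end{proof}

\section{Further discussions}\label{section-example}

It remains to prove the left-hand inequality in \eqref{decay-par}. We use a pseudo-conformal image of the lattice example of \cite{BBCRV}. A quadratic phase in the coefficients makes the datum bounded, which is what the case $p=1$ requires.

\begin{proposition}\label{example}
Let $d/2\le\al\le d$, let $R$ be large, and put $D=R^{(\al+1)/(d+1)}$. There are a Katz--Tao $\al$-set $X\subset B_{2R}(0)$, with constant $\lesssim1$ and $|X|\sim R^\al$, and a nonzero function $f$, such that
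\[
|E_{\Par^{d-1}}f|\gtrsim D^{-(d-1)/2}\|f\|_\infty\qquad\text{on }X .
\]
\end{proposition}

\begin{proof}
Put $n=d-1$ and $h=R/D\in[1,R^{1/2}]$. We parametrize the paraboloid by $\xi\in\R^n$ and absorb the Jacobian into $f$. Let $\chi$ be a smooth cutoff to the unit ball which equals $1$ for $|\xi|\le1/2$. For a small constant $c=c(n)>0$, let
\[
f(\xi)=\chi(\xi)\sum_{k\in\Z^n\cap[0,ch]^n}e\big(-\sqrt2\,|k|^2-Dk\cdot\xi\big).
\]
Hardy and Littlewood \cite{HL} proved that $\sup_x|\sum_{1\le k\le N}e(\theta k^2+kx)|\lesssim_\theta N^{1/2}$ when $\theta$ has bounded partial quotients. Hence $\|f\|_\infty\lesssim h^{n/2}$.

For $R/2\le t\le R$ and $|z|\le t/4$, non-stationary phase shows that the kernels of $U(t)\chi(D)$ and $U(t)$ at $z$ differ by a rapidly decaying function of $R$; here $\chi(D)$ is the Fourier multiplier. So for $|x|\le R/10$, up to a negligible error,
\[
|E_{\Par^{d-1}}f(x,t)|=t^{-n/2}\Big|\sum_ke\Big(\Big(\frac{D^2}{2t}-\sqrt2\Big)|k|^2-\frac{Dk\cdot x}t\Big)\Big| .
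\]
Let $X$ be the union of the unit cubes that contain a point $(x,t)$ with
\[
0.6R\le t\le0.9R,\qquad\frac{D^2}{2t}\in\sqrt2+\Z,\qquad x\in\frac tD\Z^n,\qquad|x|\le\frac R{20}.
\]
On $X$ every phase is within $O_n(c)$ of an integer. Therefore
\[
|E_{\Par^{d-1}}f|\gtrsim R^{-n/2}h^n\gtrsim D^{-n/2}\|f\|_\infty\qquad\text{on }X .
\]

There are $\sim D^2/R$ admissible times, with spacing $\sim h^2$. At each of them there are $\sim D^n$ points, with spacing $\sim h$. So $|X|\sim D^{d+1}/R=R^\al$, and for $1\le r\le R$,
\[
|X\cap B_r|\lesssim(1+r/h)^n(1+r/h^2).
\]
The logarithm of the right side is convex in $\log r$. The right side is $\lesssim r^\al$ at $r=1$ and at $r=R$, and hence for all $r$ in between.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{decay-par}]
Split the unimodular function $|E_{\Par^{d-1}}f|/E_{\Par^{d-1}}f$ on $X$ into the positive and negative parts of its real and imaginary parts. One of these four functions $0\le w\le\Id_X$ satisfies
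\[
\Big|\int w\,E_{\Par^{d-1}}f\Big|\gtrsim R^\al D^{-(d-1)/2}\|f\|_\infty .
\]
Let $\mu$ be the image of $R^{-\al}w(x)\,dx$ under $x\mapsto x/2R$. Then $c_\al(\mu)\lesssim1$ and $\|\mu\|\lesssim1$, while
\[
\int_{\Par^{d-1}}|\wh\mu(2R\xi)|\,d\sigma(\xi)\gtrsim D^{-(d-1)/2}.
\]
Hence, for $p\ge1$,
\[
\beta_p(\al,\Par^{d-1})\le\frac{(d-1)(\al+1)}{d+1}=\al-\frac{2\al-d+1}{d+1}.\qedhere
\]
\end{proof}

Proposition \ref{example} also shows that, for the paraboloid, the exponent in Theorem \ref{main} cannot be smaller than $(2\al-d+1)/(d+1)$.

Two questions are left open. First, the method does not give the exact value of $\beta_2(\al,S)$, since the Balog--Szemer\'edi--Gowers theorem already loses a constant factor in the exponent. Second, for the sphere the two sides of \eqref{decay-sph} are no longer comparable as $\al\to d/2$. At $\al=d/2$ we obtain only $\beta_2\ge d/2-C_*/d$. The reason is that Lemma \ref{near} discards an interaction only when it is smaller than $1/R$, which forces $K\ge R$.

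\end{document}
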